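\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Stable ergodicity of non-invertible maps]{Density of stable ergodicity for non-invertible volume preserving maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion of Hopf type for the ergodicity of a non-invertible volume preserving local diffeomorphism. It asks that every tangent hyperplane be transverse to the unstable manifolds of a positive measure set of pasts. Zero Lyapunov exponents are allowed.

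With this criterion we prove that, on any closed connected manifold and for any $1<r\le\infty$, stable ergodicity is $C^r$-dense among these maps. Thus the non-invertible analogue of the conjecture of C. Pugh and M. Shub holds, and it needs no partial hyperbolicity. The maps we find are stably exact and exponentially mixing.
\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the ergodicity of volume for smooth maps that are not invertible. Throughout, $M$ is a closed connected manifold of dimension $n$, and $m$ is a probability measure with a smooth positive density. We fix a Riemannian metric whose volume is $m$. A \emph{conservative covering} is a non-injective local diffeomorphism $f:M\to M$ such that $f_*m=m$. We write $C^{1+}$ for ``$C^{1+\alpha}$ for some $\alpha>0$''.

\subsection{Transversality along pasts}
The Hopf argument proves ergodicity by joining points with paths made of stable and unstable manifolds. It runs into trouble when some Lyapunov exponents may vanish, because these manifolds may then have too few dimensions.

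F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi and R. Ures \cite{RRTU} found a way around this for diffeomorphisms. Their idea has two parts. The first is a criterion that makes no hyperbolicity assumption on the measure: it only asks that certain sets, defined by the transversality of Pesin manifolds, have positive measure. The second is to obtain this transversality from the blenders of C. Bonatti and L. D\'{\i}az \cite{BD}, which make an invariant manifold behave, $C^1$-robustly, as if its dimension were larger. We state our criterion for coverings in a form modeled on theirs. The set of all pasts of a point will have an effect loosely resembling that of a blender, and no periodic orbit will be needed.

A \emph{past} of $y\in M$ is a sequence $(x_{-k})_{k\ge0}$ with $x_0=y$ and $f(x_{-k-1})=x_{-k}$. The pasts of $y$ carry a natural probability $\PP_y$, for which each preimage $x$ is chosen with probability $|\det Df(x)|^{-1}$. Given a hyperplane $H=\ker\xi\subset T_yM$, define
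\begin{equation}\label{eq.Lambda}
\Lambda^u(H)=\Big\{\text{pasts of }y:\ \limsup_{k\to\infty}\frac1k\log|\xi\circ Df^k(x_{-k})|>0\Big\}.
\end{equation}
An Oseledets regular past lies in $\Lambda^u(H)$ exactly when its unstable Pesin manifold is transverse to $H$. We shall only use the formula \eqref{eq.Lambda}, which makes sense for all pasts.

Recall that $f$ is \emph{exact} if every set that is of the form $f^{-k}(A_k)$ for all $k$ has measure $0$ or $1$. We say that $f$ is \emph{exponentially mixing} if for each $\beta\in(0,1)$ there are $C>0$ and $\theta<1$ such that, for all $u\in C^\beta$, $v\in L^2$ and $k\ge 0$,
$$\Big|\int u\,(v\circ f^k)\,dm-\int u\,dm\int v\,dm\Big|\le C\theta^k\|u\|_{C^\beta}\|v\|_{L^2}.$$

\begin{maintheorem}\label{thm.A}
Let $f$ be a $C^{1+}$ conservative covering. Assume that $\PP_y(\Lambda^u(H))>0$ for every $y\in M$ and every hyperplane $H\subset T_yM$. Then $f$ is ergodic, and in fact exact and exponentially mixing. The same holds for every $C^{1+}$ conservative covering in a $C^1$-neighborhood of $f$.
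\end{maintheorem}

The hypothesis is equivalent to a uniform estimate (Lemma \ref{lem.uniform}) that has appeared before. It is a case of the \emph{virtual expansion} of M. Tsujii \cite{Ts2}, who proved that the transfer operator of a smooth virtually expanding map is quasi-compact on a Sobolev space. This leaves finitely many ergodic components. For random conservative diffeomorphisms, J. DeWitt and D. Dolgopyat \cite{DD} call the corresponding estimate \emph{coexpansion on average}, and reach a similar conclusion. With Z. Zhang \cite{DDZ}, they prove ergodicity of random systems under expansion and irreducibility conditions, using a multilinear Kakeya estimate. The new point in Theorem \ref{thm.A} is that there is only one component, with no further hypothesis such as transitivity or accessibility. This is what the Hopf argument provides.

\subsection{The Pugh--Shub conjecture for non-invertible maps}
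A $C^{1+}$ volume preserving map is \emph{stably ergodic} if all $C^{1+}$ volume preserving maps $C^1$-close to it are ergodic. C. Pugh and M. Shub conjectured that this property is $C^r$-dense among partially hyperbolic conservative diffeomorphisms \cite{PS}. This was proved for one-dimensional center in \cite{RRU}, see also \cite{BW}. Density in the $C^1$ topology was proved for two-dimensional center in \cite{RRTU}, and for any center by A. Avila, S. Crovisier and A. Wilkinson \cite{ACW}. For diffeomorphisms some hypothesis is necessary, since KAM theory gives $C^\infty$-open sets of non-ergodic ones \cite{Yo}.

M. Andersson, P. Carrasco and R. Saghin \cite[\S1.3]{ACS} observed that stable ergodicity had hardly been studied for non-invertible maps, and suggested extending the Pugh--Shub program to them. The basic question of that program is the following.

\begin{problem}\label{problem}
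Is stable ergodicity $C^r$-dense among conservative coverings, or at least among the partially hyperbolic ones?
\end{problem}

Let us recall what is known. M. Andersson \cite{An1} proved that conservative coverings of $\mathbb T^2$ are transitive when their linear part is hyperbolic or expanding. Stably ergodic coverings of $\mathbb T^2$ with no dominated splitting were constructed in \cite{ACS}, and in further homotopy classes by V. Janeiro \cite{Ja} and by S. Ram\'{\i}rez and K. Vivas \cite{RV}. Stably ergodic examples with positive exponents are given in \cite{An2}. In the partially hyperbolic case, R. Gu \cite{Gu} treated a class of skew products on $\mathbb T^2$. A. Hammerlindl and A. Tyler \cite{HT} showed that accessibility implies ergodicity if the map is center bunched and has constant Jacobian. Outside the conservative setting, M. Tsujii \cite{Ts1} proved that generic partially hyperbolic surface endomorphisms have finitely many physical measures. As far as we know, the literature does not answer Problem \ref{problem} even for partially hyperbolic maps of $\mathbb T^2$. We answer it in general.

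\begin{maintheorem}\label{thm.B}
Let $1<r\le\infty$. Stable ergodicity is $C^r$-dense among the $C^r$ conservative coverings of $M$. More precisely, this space contains a $C^1$-open and $C^r$-dense set of maps that are stably ergodic, exact and exponentially mixing.
\end{maintheorem}

Nothing is assumed about the dimension, the homotopy class, the Jacobian, or the existence of invariant bundles. In particular, there is no KAM obstruction to ergodicity once the degree is at least two.

If $f$ is any smooth self-covering of $M$, Moser's theorem \cite{Mo} gives a diffeomorphism $h$ isotopic to the identity with $h_*(f_*m)=m$. Applying Theorem \ref{thm.B} near $h\circ f$, we get:

\begin{corollary}
Every non-injective $C^\infty$ local diffeomorphism of $M$ is homotopic to a stably ergodic, exponentially mixing conservative covering.
\end{corollary}

Section \ref{sec.sketch} outlines the proof of Theorem \ref{thm.B}, and Section \ref{sec.prelim} collects the tools. Theorem \ref{thm.A} is proved in Section \ref{sec.criterion}, which ends with an example. The perturbation is carried out in Section \ref{sec.density}.

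\section{Sketch of the proof of the density of stable ergodicity}\label{sec.sketch}
Let $f$ be a conservative covering and put $p_N(x)=|\det Df^N(x)|^{-1}$. The invariance of $m$ means that
$$\sum_{x\in f^{-N}(y)}p_N(x)=1\qquad\text{for all }y\in M,\ N\ge1.$$
For $N=1$ this sum has at least two terms, each bounded away from zero. Hence there is $\kappa>1$ such that
\begin{equation}\label{eq.kappa}
|\det Df|\ge\kappa\quad\text{everywhere.}
\end{equation}
So along every past there is at least one expanding direction. This is the only hyperbolicity we shall use. It corresponds to the remark in \cite{RRTU} that a dominated splitting of the center forces a non-zero center exponent at almost every point.

One direction is far from enough for the Hopf argument. We want it to depend on the past so strongly that no hyperplane contains it for most pasts. Let $S^*M$ be the unit cotangent bundle. We call $f$ \emph{coexpanding} if for some $N\ge1$
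\begin{equation}\label{eq.coexp}
\sum_{x\in f^{-N}(y)}p_N(x)\log|\xi\circ Df^N(x)|>0\qquad\text{for all }y\in M,\ \xi\in S^*_yM.
\end{equation}
By compactness, this is a $C^1$-open condition. We shall see that it is equivalent to the hypothesis of Theorem \ref{thm.A}. Theorem \ref{thm.B} then comes down to the following statement.

\begin{maintheorem}\label{thm.C}
Let $f$ be a $C^{1+}$ conservative covering. Every $C^\infty$-neighborhood of the identity contains a volume preserving diffeomorphism $\psi$ such that $\psi^{-1}\circ f$ is coexpanding.
\end{maintheorem}

To prove it, we fix a large $N$ and choose $\psi$ at random, with independent parameters on balls whose radius is a negative power of $N$. By \eqref{eq.kappa}, a past of length $N$ expands all covectors except those exponentially close to some hyperplane. So an amplitude of $e^{-\sqrt N}$ is enough to move a given covector out of this bad set, and such a perturbation is small in every $C^r$ topology.

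Since $f$ is not invertible, typical pasts go through different balls and do not come back to them. Therefore $K$ pasts give $K$ independent chances to expand the covector. When $K$ is large, the probability of failure is so small that all covectors can be treated at once. The use of many independent branches against a fine net of initial conditions comes from the transversality arguments of M. Tsujii \cite{Ts1}.

\section{Preliminaries}\label{sec.prelim}
Let $f$ be a $C^{1+\alpha}$ conservative covering, with $0<\alpha<1$. Fix $\Gamma>1$ strictly larger than the maxima of $\|Df\|$ and $\|Df^{-1}\|$. We write $\xi A$ for $\xi\circ A$. Constants denoted by $C$ never depend on the iterate $N$. Those that may depend on it are denoted by $C_N$.

\subsection{Uniform transversality}
For $s>0$, put
$$Q_N(s)=\max_{y\in M,\ \xi\in S^*_yM}\ \sum_{x\in f^{-N}(y)}p_N(x)\,|\xi Df^N(x)|^{-2s}.$$
The chain rule gives $Q_{N+N'}(s)\le Q_N(s)Q_{N'}(s)$. The next lemma is a standard argument from the theory of random matrix products.

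\begin{lemma}\label{lem.uniform}
The following are equivalent:
\begin{enumerate}
\item $\PP_y(\Lambda^u(H))>0$ for all $y$ and all hyperplanes $H\subset T_yM$;
\item $f$ is coexpanding;
\item for every small $s>0$, $Q_N(s)$ tends to $0$ exponentially fast.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Markov chain on $S^*M$ that goes from $\xi\in S_y^*M$ to $\xi Df(x)/|\xi Df(x)|$ with probability $p_1(x)$, for each $x\in f^{-1}(y)$. Its transition operator $\Pi$ preserves continuous functions. The sum in \eqref{eq.coexp} equals $\sum_{k<N}\Pi^k\varphi(\xi)$, where $\varphi(\xi)=\sum_xp_1(x)\log|\xi Df(x)|$.

Suppose that (2) fails, and choose for each $N$ a covector $\xi_N$ at which this sum is not positive. Average the first $N$ distributions of the chain started at $\xi_N$, and take a weak limit. We get a stationary probability $\nu$ with $\int\varphi\,d\nu\le0$. Passing to an ergodic component, we may assume that $\nu$ is ergodic. By Birkhoff's theorem, for $\nu$-almost every $\xi$ and almost every past, the upper limit in \eqref{eq.Lambda} equals $\int\varphi\,d\nu\le0$. So (1) fails.

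Assume (2). Since $t^{-2s}=1-2s\log t+O(s^2)$ uniformly for $t\in[\Gamma^{-N},\Gamma^N]$, we have $Q_N(s)<1$ for the $N$ of \eqref{eq.coexp} and all small $s$. Submultiplicativity gives (3). Finally, (3) implies $\PP_y(\Lambda^u(H))=1$, by Markov's inequality and the Borel--Cantelli lemma.
\end{proof}

\subsection{The transfer operator and Sobolev spaces}
The \emph{transfer operator} is
$$\cL u(y)=\sum_{x\in f^{-1}(y)}p_1(x)u(x).$$
It preserves integrals, and on $L^2(m)$ it is the adjoint of the isometry $v\mapsto v\circ f$. Hence
\begin{equation}\label{eq.L2}
\|\cL u\|_{L^2}\le\|u\|_{L^2},\quad\text{with equality if and only if }u=(\cL u)\circ f.
\end{equation}
For $0<s<1$ and a complex function $u$, let
$$[u]^2=\iint\frac{|u(z)-u(z')|^2}{d(z,z')^{n+2s}}\,dm(z)\,dm(z').$$
The Sobolev space $H^s$ has norm $\|u\|_{H^s}=\|u\|_{L^2}+[u]$. It contains $C^\beta$ for $\beta>s$, and its inclusion in $L^2$ is compact and has dense image. We use the same seminorm on Euclidean spaces, where
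\begin{equation}\label{eq.fourier}
[w]^2=c_{n,s}\int|\xi|^{2s}|\widehat w(\xi)|^2\,d\xi.
\end{equation}
See \cite{DPV} for these facts.

\begin{theorem}[C. Ionescu Tulcea, G. Marinescu \cite{IM}, H. Hennion \cite{He}]\label{thm.IM}
Let $T$ be a bounded operator on $H^s$ that does not increase the $L^2$ norm. Assume that $\|T^Nu\|_{H^s}\le\frac12\|u\|_{H^s}+C_N\|u\|_{L^2}$ for some $N$ and all $u$. Then $H^s$ is the direct sum of two closed invariant subspaces. The first is spanned by finitely many eigenvectors with eigenvalues of modulus one. On the second, the spectral radius of $T$ is less than one.
\end{theorem}

\subsection{Inverse branches}\label{ss.charts}
Given $N$, take $\tau>0$ small and a maximal $\tau$-separated set $\{y_j\}\subset M$. The balls $B(y_j,\tau)$ cover $M$. Let $U_j=B(y_j,2\tau)$ and $U'_j=B(y_j,4\tau)$. Each point lies in at most $C$ of the $U'_j$. We identify $U'_j$ with a ball of $T_{y_j}M$ through the exponential map, which is $2$-bi-Lipschitz there.

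For $x\in f^{-N}(y_j)$, let $A_x=Df^N(x)$. Let $h_x:U'_j\to M$ be the inverse branch of $f^N$ that sends $y_j$ to $x$, and let $V_x=h_x(U'_j)$. The map
$$k_x=h_x\circ A_x:\ A_x^{-1}U'_j\to V_x$$
is defined on a convex subset of $T_xM$, and its derivative at $0$ is the identity. So we can fix $\tau$, depending on $N$, in such a way that:
\begin{enumerate}
\item[(a)] each $k_x$ is $2$-bi-Lipschitz;
\item[(b)] $\frac12p_N(x)\le p_N\le2p_N(x)$ on $V_x$;
\item[(c)] each point of $M$ lies in at most $C$ of the sets $V_x$.
\end{enumerate}
Item (c) holds because, for a given $j$, the sets $V_x$ partition $f^{-N}(U'_j)$.

\section{A criterion for ergodicity}\label{sec.criterion}
In this section we prove Theorem \ref{thm.A}. Until \S\ref{ss.example}, $f$ is a coexpanding $C^{1+\alpha}$ conservative covering.

The proof has two parts. The first is the Hopf argument. Two nearby points can be joined by a path with $K$ legs, each of which is contracted by a factor $e^{-cN}$ along a different past of length $N$. An invariant function varies along a leg exactly as it does along the contracted leg. Thus its mean oscillation at scale $r$ is at most a constant times its mean oscillation at scale $e^{-cN}r$. What matters is that $K$, and hence this constant, does not depend on $N$. It follows that a non-constant invariant function has no Sobolev regularity at all.

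The second part shows that only functions with some Sobolev regularity need to be considered.

\subsection{The Hopf argument}
We begin with the following property: a bounded number of pasts supply all $n$ dimensions.

\begin{lemma}\label{lem.legs}
There are $K\ge1$ and $c>0$ such that the following holds for all large $N$ and all $y\in M$. Choose $x_1,\dots,x_K\in f^{-N}(y)$ independently, with weights $p_N$. Then, with probability at least $\frac12$, every $v\in T_yM$ can be written as
\begin{equation}\label{eq.legs}
v=\sum_{i=1}^KDf^N(x_i)w_i,\qquad |w_i|\le e^{-cN}|v|.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem.uniform} there are $s,b>0$ with $Q_N(s)\le e^{-bN}$ for large $N$. Put $c=b/(8s)$. By Markov's inequality, for a given $\xi\in S_y^*M$ the probability that $|\xi Df^N(x_i)|\le2e^{cN}$ is at most $(2e^{cN})^{2s}e^{-bN}\le e^{-bN/2}$.

Take a $\Gamma^{-N}$-dense subset of $S_y^*M$ with at most $C\Gamma^{nN}$ elements, and fix $K>2n\log\Gamma/b$. With probability at least $1-C\Gamma^{nN}e^{-KbN/2}\ge\frac12$, each $\xi$ in this subset satisfies $\max_i|\xi Df^N(x_i)|>2e^{cN}$. In that case
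$$\max_i|\xi Df^N(x_i)|\ge2e^{cN}-1\ge e^{cN}\qquad\text{for all }\xi\in S^*_yM.$$
So the adjoint of the map $(w_i)\mapsto\sum_iDf^N(x_i)w_i$ multiplies all norms by at least $e^{cN}$. This map therefore has a right inverse of norm at most $e^{-cN}$.
\end{proof}

\begin{proposition}\label{prop.hopf}
Let $u\in H^s$ for some $s\in(0,1)$. If $u\circ f=\lambda u$ almost everywhere, with $|\lambda|=1$, then $u$ is constant.
\end{proposition}

\begin{proof}
Define the mean oscillation at scale $r$ by
$$\omega(r)=r^{-n}\iint_{d(z,z')\le r}|u(z)-u(z')|\,dm(z)\,dm(z').$$
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq.omega}
\omega(r)\le C[u]\,r^s.
\end{equation}
Fix a large $N$ and use the notation of \S\ref{ss.charts}. Let $0<r<\tau/(K\Gamma^N)$, let $\delta=4e^{-cN}r$, and put
$$G(z)=\delta^{-n}\int_{B(z,2\delta)}|u(z)-u(\zeta)|\,dm(\zeta).$$
Then $\int G\,dm=2^n\omega(2\delta)$. Averaging the triangle inequality over $\zeta\in B(z,\delta)$, we get
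\begin{equation}\label{eq.G}
|u(z)-u(z')|\le C\big(G(z)+G(z')\big)\qquad\text{if }d(z,z')\le\delta.
\end{equation}

Fix $j$ and $v\in T_{y_j}M$ with $|v|\le2r$. Take $x_1,\dots,x_K\in f^{-N}(y_j)$ for which the conclusion of Lemma \ref{lem.legs} holds, and $w_i$ as in \eqref{eq.legs}. Let $v_0=0$ and $v_i=v_{i-1}+A_{x_i}w_i$. For $y\in U_j$, the points $y+v_i$ lie in $U'_j$, and they are the corners of a path from $y$ to $y+v$. By (a), the branch $h_{x_i}$ contracts the $i$-th leg:
$$d\big(h_{x_i}(y+v_{i-1}),\,h_{x_i}(y+v_i)\big)\le2|w_i|\le\delta.$$
We also have $u=\lambda^Nu\circ h_{x_i}$ almost everywhere on $U'_j$. So, by \eqref{eq.G}, for almost every $y\in U_j$,
$$|u(y+v)-u(y)|\le C\sum_{i=1}^K\Big(G\big(h_{x_i}(y+v_{i-1})\big)+G\big(h_{x_i}(y+v_i)\big)\Big).$$
The vectors $v_i$ do not depend on $y$. Integrating, we obtain
$$\int_{U_j}|u(y+v)-u(y)|\,dy\le C\sum_{i=1}^K\int_{U'_j}G\circ h_{x_i}\,dm.$$
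This holds for a set of $K$-tuples of probability at least $\frac12$. Averaging over them and using (b),
$$\int_{U_j}|u(y+v)-u(y)|\,dy\le CK\!\!\sum_{x\in f^{-N}(y_j)}\!\!p_N(x)\int_{U'_j}G\circ h_x\,dm\le CK\int_{U'_j}\cL^NG\,dm.$$
Now average over $|v|\le2r$ and add over $j$. Since $\int\cL^NG\,dm=\int G\,dm$, we find
\begin{equation}\label{eq.contraction}
\omega(r)\le C_0\,\omega(8e^{-cN}r)\qquad\text{for all }r<\tau/(K\Gamma^N),
\end{equation}
where $C_0\ge1$ does not depend on $N$.

Choose $N$ so that $C_0(8e^{-cN})^s<1$. Iterating \eqref{eq.contraction} and using \eqref{eq.omega}, we get $\omega(r)=0$ for small $r$. Thus $u$ is almost everywhere constant on small balls. As $M$ is connected, $u$ is constant.
\end{proof}

\subsection{Regularity}
For smooth maps, the following estimate is essentially due to M. Tsujii \cite{Ts2}. We include a proof for $C^{1+\alpha}$ maps.

\begin{proposition}\label{prop.LY}
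Let $0<s<\alpha$. For all $N\ge1$ and $u\in H^s$,
$$[\cL^Nu]^2\le C\,Q_N(s)\,[u]^2+C_N\|u\|_{L^2}^2.$$
\end{proposition}

\begin{proof}
Use the notation of \S\ref{ss.charts}. Take smooth functions $0\le\chi_j\le1$, equal to $1$ on $U_j$ and compactly supported in $U'_j$. Regard $u_j=\chi_j\cL^Nu$ as a function on $T_{y_j}M$. Two points at distance at most $\tau$ lie in a common $U_j$, so
\begin{equation}\label{eq.LY1}
[\cL^Nu]^2\le C\sum_j[u_j]^2+C_N\|u\|_{L^2}^2.
\end{equation}

For $x\in f^{-N}(y_j)$, define functions on $T_xM$, extended by zero outside $A_x^{-1}U'_j$, by
$$b_x=(\chi_j\circ A_x)\,\frac{p_N\circ k_x}{p_N(x)},\qquad w_x=b_x\cdot(u\circ k_x).$$
Then $u_j=\sum_xp_N(x)\,w_x\circ A_x^{-1}$. As $p_N(x)|\det A_x|=1$, this gives $\widehat u_j(\xi)=\sum_x\widehat w_x(\xi A_x)$. By the Cauchy--Schwarz inequality and the definition of $Q_N(s)$,
$$|\xi|^{2s}|\widehat u_j(\xi)|^2\le Q_N(s)\sum_x|\det A_x|\,|\xi A_x|^{2s}\,|\widehat w_x(\xi A_x)|^2.$$
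Integrating and using \eqref{eq.fourier}, we get
\begin{equation}\label{eq.LY2}
[u_j]^2\le Q_N(s)\sum_{x\in f^{-N}(y_j)}[w_x]^2.
\end{equation}

The function $b_x$ is $\alpha$-H\"older, and $0\le b_x\le2$ by (b). Since $s<\alpha$, we have $\int|b_x(z)-b_x(z')|^2|z-z'|^{-n-2s}\,dz\le C_N$ for every $z'$. For $z'$ in the domain of $k_x$, write
$$w_x(z)-w_x(z')=b_x(z)\big(u(k_xz)-u(k_xz')\big)+\big(b_x(z)-b_x(z')\big)u(k_xz'),$$
where the first term is zero if $z$ is outside that domain. Together with (a), this yields
$$[w_x]^2\le C\iint_{V_x\times V_x}\frac{|u(z)-u(z')|^2}{d(z,z')^{n+2s}}\,dm\,dm+C_N\int_{V_x}|u|^2\,dm.$$
By (c), the sum over all $j$ and $x$ is at most $C[u]^2+C_N\|u\|_{L^2}^2$. We conclude with \eqref{eq.LY1} and \eqref{eq.LY2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.A}}
By Lemma \ref{lem.uniform} the hypothesis is equivalent to coexpansion, which is $C^1$-open. So it is enough to prove that a coexpanding $C^{1+\alpha}$ conservative covering $f$ is exact and exponentially mixing.

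Given $\beta$, take $0<s<\min(\alpha,\beta)$ so small that $Q_N(s)\to0$. Proposition \ref{prop.LY} with $N=1$ shows that $\cL$ is bounded on $H^s$. With $N$ large, it shows that Theorem \ref{thm.IM} applies to $\cL$.

Let $u\in H^s$ satisfy $\cL u=\lambda u$ with $|\lambda|=1$. By \eqref{eq.L2} we have $u=\lambda\,u\circ f$, so $u$ is constant by Proposition \ref{prop.hopf}. Hence the first subspace in Theorem \ref{thm.IM} consists of the constants. As $\cL$ preserves integrals, there are $C>0$ and $\theta<1$ such that
$$\Big\|\cL^ku-\int u\,dm\Big\|_{H^s}\le C\theta^k\|u\|_{H^s}.$$
Since $\int u\,(v\circ f^k)\,dm=\int(\cL^ku)\,v\,dm$, this gives exponential mixing.

By density, $\cL^ku\to\int u\,dm$ in $L^2$ for all $u\in L^2$. If $A=f^{-k}(A_k)$ for every $k$, then $u=\mathbf 1_A-m(A)$ satisfies $\|\cL^ku\|_{L^2}=\|u\|_{L^2}$ for every $k$. So $u=0$. Thus $f$ is exact, and in particular ergodic. \qed

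\subsection{An example with a zero exponent}\label{ss.example}
Consider $f(x,y)=(2x,\,y+\phi(x))$ on $\mathbb T^2$, where $\phi:\mathbb T\to\RR$ is smooth. Its Lyapunov exponents are $\log2$ and $0$. Let $H=\ker(a\,dx+b\,dy)$. A past with first coordinates $x_{-k}$ belongs to $\Lambda^u(H)$ if and only if $a+bS\ne0$, where
$$S=\sum_{k\ge1}2^{-k}\phi'(x_{-k}).$$
For $\phi=0$ the map is not ergodic, and the hypothesis of Theorem \ref{thm.A} fails only for horizontal lines. So it must be required for every hyperplane.

In general, suppose that the hypothesis fails at some point. Then the continuous function $S$ is constant on the pasts of that point, and hence on the pasts of each of its preimages. The first coordinates of these preimages are dense, so $S$ is a continuous function of $x_0$ alone. It satisfies $\phi'(x)=2S(2x)-S(x)$, and therefore $\phi$ is cohomologous to a constant.

This is not the case for $\phi(x)=\cos2\pi x$, whose averages on the orbits $\{0\}$ and $\{\frac13,\frac23\}$ differ. So Theorem \ref{thm.A} applies to this map (compare \cite{Gu}). In contrast with the criterion of \cite{RRTU}, ours does not imply that the measure is hyperbolic.

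\section{Proof of Theorem \ref{thm.B}}\label{sec.density}
The coexpanding maps form a $C^1$-open set. By Lemma \ref{lem.uniform} and Theorem \ref{thm.A}, they have all the properties stated in Theorem \ref{thm.B}. If $f$ is $C^r$ and $\psi$ tends to the identity in the $C^\infty$ topology, then $\psi^{-1}\circ f$ tends to $f$ in the $C^r$ topology. So it only remains to prove Theorem \ref{thm.C}.

If $n=1$, then $f$ itself is coexpanding by \eqref{eq.kappa}. Assume $n\ge2$. Fix $\delta_0>0$ such that distinct points with the same image under $f$ are more than $2\delta_0$ apart. Fix also
\begin{equation}\label{eq.constants}
\gamma=\frac{\log\kappa}{3n},\qquad\text{and }\eps>0\text{ such that }(1-\eps)\gamma>\eps\log\Gamma.
\end{equation}
For a large integer $N$, put
$$\ell=\Big\lceil\frac{2\log N}{\log\kappa}\Big\rceil,\qquad\rho=\frac{\delta_0}{3}\,\Gamma^{-\ell},\qquad a=e^{-\sqrt N}.$$
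Note that $\Gamma^\ell$ and $1/\rho$ are bounded by a power of $N$.

\subsection{A family of perturbations}
A diffeomorphism $\psi$ acts on $S^*M$ by the map $\widehat\psi$ that sends $\xi\in S^*_xM$ to the normalization of $\xi D\psi(x)^{-1}$. Let $\vol$ be the Liouville probability on $S^*M$.

\begin{lemma}\label{lem.family}
For each large $N$ there are a finite set $\cI$, subsets $I(x)\subset\cI$ depending measurably on $x\in M$, and a smooth family of volume preserving diffeomorphisms $\psi_t$, $t\in[-a,a]^\cI$, such that:
\begin{enumerate}
\item $\psi_t$ tends to the identity in the $C^\infty$ topology as $N\to\infty$, uniformly in $t$;
\item the germ of $\psi_t$ at $x$ depends only on the $t_l$ with $l\in I(x)$, and $I(x)\cap I(x')=\emptyset$ if $d(x,x')>3\rho$;
\item if $t$ is uniformly distributed, then for every $\xi\in S^*M$ and every Borel set $E\subset S^*M$, the probability that $\widehat\psi_t(\xi)\in E$ is at most $e^{2n\sqrt N}\vol(E)$.
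\end{enumerate}
\end{lemma}

\begin{proof}
Take a basis of the space of divergence free affine vector fields on $\RR^n$. Each of its elements $Y$ coincides on $B(0,\frac12)$ with a smooth divergence free field supported in $B(0,1)$. To see this, cut off a primitive of the closed form $i_Y(dx_1\wedge\dots\wedge dx_n)$.

Fix a finite atlas in which $m$ is Lebesgue measure. Copy these fields into the charts, by translating and rescaling the variable, so that their supports have diameter at most $\rho$ and the copies of $B(0,\frac12)$ cover $M$. We get divergence free fields $X_l$, $l\in\cI$, with $\#\cI\le C\rho^{-n}$ and $\|X_l\|_{C^k}=O(\rho^{-k})$ for each $k$. Let $\psi_t$ be the composition, in a fixed order, of the time $t_l$ maps of the $X_l$.

Since $a$ is smaller than every power of $\rho$, item (1) holds. For the same reason, points move by less than $\rho/2$ during the whole composition. So (2) holds, with $I(x)$ the set of $l$ such that the support of $X_l$ meets $B(x,\rho)$.

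Let $\widehat X_l$ be the lift of $X_l$ to $S^*M$, and fix $\xi\in S^*M$. The volume preserving affine group acts transitively on $S^*\RR^n$. Near the base point of $\xi$, every divergence free affine field of norm one is a combination, with bounded coefficients, of the fields of a single copy. So there are $2n-1$ indices $l$ for which the vectors $\widehat X_l(\xi)$ form a matrix $T$ with $|\det T|\ge1/C$. Both $\|T\|$ and $\|T^{-1}\|$ are at most $N^C$.

Fix all the other parameters. As a function of the chosen ones, $\widehat\psi_t(\xi)$ has derivative $T+O(aN^C)$ in a chart of $S^*M$. Hence it is injective on $[-a,a]^{2n-1}$, with Jacobian at least $1/(2C)$. The probability in (3) is therefore at most $Ca^{-(2n-1)}\vol(E)$, which gives the stated bound for large $N$.
\end{proof}

Put $g_t=\psi_t^{-1}\circ f$. This is a conservative covering with the same fibers and the same Jacobian as $f$. For large $N$ the maps $g_t$ are uniformly $C^{1+\alpha}$, and $\|Dg_t^{\pm1}\|\le\Gamma$. In the rest of this section, pasts are those of $g_t$, and are cut at length $N$. Thus $x_{-k-1}$ is an $f$-preimage of $\psi_t(x_{-k})$.

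\subsection{Typical pasts do not collide}
Let $K$ be an integer, to be fixed independently of $N$. Consider $K$ independent pasts $(x^i_{-k})$ of a point $y$. We say that they \emph{collide} if
$$d(x^i_{-\ell},x^{i'}_{-k})\le3\rho\qquad\text{for some }(i',k)\ne(i,\ell),\ 0\le k\le N.$$

\begin{lemma}\label{lem.collide}
For all $t$ and $y$, the probability of a collision is at most $K^2(N+1)/N^2$.
\end{lemma}

\begin{proof}
Consider a single random past, and let $k\ge\ell$. Let $z$ be either a given point of $M$, or the point $x_{-k'}$ for a given $k'<k$. We claim that the probability that $d(x_{-k},z)\le3\rho$ is at most $\kappa^{-\ell}$.

Indeed, this event implies that $d(x_{-k+q},g_t^q(z))\le\delta_0$ for $0\le q<\ell$. The point $g_t^q(z)$ is known before $x_{-k+q}$ is chosen; in the second case it is $g_t^{k-k'-1}(x_{-k+q+1})$. At most one preimage of $x_{-k+q+1}$ lies within $\delta_0$ of it. So $\ell$ successive choices are forced, and each has probability at most $1/\kappa$ by \eqref{eq.kappa}. This proves the claim.

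If $i'\ne i$, we condition on the $i'$-th past and apply the claim at time $\ell$. If $i'=i$, we apply it at time $\max(k,\ell)$. There are at most $K^2(N+1)$ cases, and $\kappa^{-\ell}\le N^{-2}$.
\end{proof}

\subsection{The estimate for one covector}
Let $\xi\in S^*_yM$. We call a past of $y$ \emph{slow} for $\xi$ if
$$|\xi Dg_t^N(x_{-N})|\le2e^{\gamma N}.$$
Let $Z_t(\xi)$ be the probability that $K$ independent pasts of $y$ are all slow for $\xi$ and do not collide.

\begin{lemma}\label{lem.mean}
For large $N$ and every $\xi\in S^*M$, the mean of $Z_t(\xi)$ over $t\in[-a,a]^\cI$ is at most $e^{-\gamma KN}$.
\end{lemma}

\begin{proof}
First we separate the choice of the pasts from that of $t$. Take a Borel map $\sigma:M\times[0,1]\to M$ with $\sigma(z,\vartheta)\in f^{-1}(z)$, such that each $x\in f^{-1}(z)$ is attained on a set of $\vartheta$ of length $p_1(x)$. Given independent uniform variables $\vartheta^i_k$, the rule
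$$x^i_0=y,\qquad x^i_{-k-1}=\sigma\big(\psi_t(x^i_{-k}),\vartheta^i_k\big)$$
produces $K$ independent pasts with the right distribution. By Fubini's theorem, it is enough to fix all the $\vartheta^i_k$ and bound the probability in $t$ that these pasts are slow and do not collide. We reveal the coordinates of $t$ in three stages.

\emph{First stage.} For $k=0,\dots,\ell-1$ in turn, reveal the coordinates in the sets $I(x^i_{-k})$. By Lemma \ref{lem.family}(2), this determines the points $z_i=x^i_{-\ell}$ and the covectors $\xi_i=\xi Dg_t^\ell(z_i)$. Note that $|\xi_i|\ge\Gamma^{-\ell}$. The choice of which coordinates to reveal depends only on values already seen, so the remaining ones are still independent and uniform. If a collision has already occurred, there is nothing to bound. Otherwise the sets $I(z_1),\dots,I(z_K)$ are pairwise disjoint, and none of their coordinates has been revealed.

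\emph{Second stage.} Reveal all the coordinates outside $\bigcup_iI(z_i)$. Let $t^\circ$ be the parameter that has these coordinates and vanishes on $\bigcup_iI(z_i)$. For $z\in M$, start from $x^\circ_{-\ell-1}=\sigma(z,\vartheta^i_\ell)$ and follow the rule above, with $t^\circ$ in place of $t$, down to a point $x^\circ_{-N}$. Define
$$B_i(z)=D\big(f\circ g_{t^\circ}^{N-\ell-1}\big)(x^\circ_{-N}).$$
This is a linear map onto $T_zM$, and $\|B_i(z)\|\ge\kappa^{(N-\ell)/n}=e^{3\gamma(N-\ell)}$ by \eqref{eq.kappa}. The Borel set
$$E_i=\bigcup_{z\in M}\big\{\eta\in S^*_zM:\ |\eta B_i(z)|\le4\Gamma^\ell e^{\gamma N}\big\}$$
depends only on the coordinates revealed so far. Its fiber over $z$ lies in a band $\{\eta:|\eta(e_z)|\le4\Gamma^\ell e^{\gamma N}/\|B_i(z)\|\}$, for some unit vector $e_z$. Hence
\begin{equation}\label{eq.E}
\vol(E_i)\le N^Ce^{-2\gamma N}.
\end{equation}

\emph{Third stage.} Reveal the remaining coordinates. If there is no collision, then $\psi_t$ and $\psi_{t^\circ}$ have the same germ at each $x^i_{-k}$ with $k>\ell$. By induction on $k$, the $i$-th past then continues as in the second stage with $z=\psi_t(z_i)$, and
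$$\xi Dg_t^N(x^i_{-N})=\xi_i\,D\psi_t(z_i)^{-1}\,B_i(\psi_t(z_i)).$$
Moreover, $|\xi_iD\psi_t(z_i)^{-1}|\ge\frac12\Gamma^{-\ell}$. So if all the pasts are also slow, we must have
$$\widehat\psi_t\big(\xi_i/|\xi_i|\big)\in E_i\qquad\text{for }i=1,\dots,K.$$
Given the first two stages, the $i$-th of these events depends only on the coordinates in $I(z_i)$. They are therefore independent. By Lemma \ref{lem.family}(3) and \eqref{eq.E}, each has probability at most $e^{2n\sqrt N}N^Ce^{-2\gamma N}\le e^{-\gamma N}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.C}}
For $\xi\in S^*_yM$, let $R_t(\xi)$ be the probability that a past of $y$ satisfies $|\xi Dg_t^N(x_{-N})|\le e^{\gamma N}$. We look for $t$ such that $R_t\le\eps$ on all of $S^*M$.

Let $\xi,\xi'\in S^*M$ be at distance at most $e^{-C_1N}$, where $C_1>\log\Gamma$. The inverse branches of $g_t$ match the pasts of their base points, and matched pasts stay within distance $\Delta=\Gamma^Ne^{-C_1N}$. As the $g_t$ are uniformly $C^{1+\alpha}$, the logarithms of their probabilities differ by at most $CN\Delta^\alpha$. The corresponding norms $|\xi Dg_t^N|$ and $|\xi'Dg_t^N|$ differ by at most $CN\Gamma^N\Delta^\alpha$. Fix $C_1$, depending only on $f$, so that both bounds tend to $0$. Then, for large $N$, the pasts that are slow for $\xi'$ have probability at least $R_t(\xi)/2$.

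Choose an $e^{-C_1N}$-dense set $\cN\subset S^*M$ with at most $e^{C_2N}$ elements, where $C_2$ depends only on $f$. Now fix $K>C_2/\gamma$. By Lemma \ref{lem.mean}, the mean over $t$ of $\sum_{\xi'\in\cN}Z_t(\xi')$ tends to $0$ as $N\to\infty$. So for each large $N$ there is $t$ such that
\begin{equation}\label{eq.choice}
Z_t(\xi')<\tfrac12(\eps/2)^K\qquad\text{for all }\xi'\in\cN.
\end{equation}
Suppose that $R_t(\xi)>\eps$ for some $\xi$, and take $\xi'\in\cN$ within $e^{-C_1N}$ of $\xi$. By Lemma \ref{lem.collide},
$$Z_t(\xi')\ge(\eps/2)^K-K^2(N+1)/N^2,$$
which contradicts \eqref{eq.choice} for large $N$. Hence $R_t\le\eps$ everywhere.

Every past satisfies $|\xi Dg_t^N(x_{-N})|\ge\Gamma^{-N}$. So, for $g_t$, the sum in \eqref{eq.coexp} is at least
$$(1-\eps)\gamma N-\eps N\log\Gamma,$$
which is positive by \eqref{eq.constants}. Thus $g_t=\psi_t^{-1}\circ f$ is coexpanding. By Lemma \ref{lem.family}(1), $\psi_t$ lies in any prescribed $C^\infty$-neighborhood of the identity when $N$ is large. This proves Theorem \ref{thm.C}, and with it Theorem \ref{thm.B}. \qed

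\end{document}
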